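\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\F{\mathbb{F}}
\def\GL{{\rm GL}}\def\GU{{\rm GU}}\def\SL{{\rm SL}}\def\SU{{\rm SU}}
\def\Lu{{\rm R}}\def\Supp{{\rm Supp}}\def\End{{\rm End}}
\def\ep{\epsilon}\def\la{\lambda}\def\al{\alpha}\def\ga{\gamma}
\def\dd{\delta}\def\lan{\langle}\def\ran{\rangle}

\title{On bounds for decomposition numbers of $\SU(n,q)$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an $\ell$-block of $\GU_n(q)$ or $\SU_n(q)$, where $\ell\nmid q$, with defect groups of rank $r$. We show that its decomposition numbers are at most $2^{Cr^5}$ for an absolute constant $C$, whatever $n$, $q$, $\ell$ and the order of the defect groups. For $\GU_n(q)$ the same bound holds for the number of composition factors of any irreducible character reduced modulo $\ell$. The proof rests on a positivity property of Brauer characters seen as symmetric functions.
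\end{abstract}

\maketitle

\section*{Introduction}

Jordan decomposition reduces the character theory of finite unitary groups to unipotent characters (see [C13] for $\SU_n(q)$). By [BoR03] it also reduces the $\ell$-modular theory of $\GU_n(q)$ to unipotent blocks. The main problem left is to understand the decomposition numbers of those blocks. When $-q$ has even order modulo $\ell$, they are given by general linear groups [GH97]. At the other primes, called unitary, they are known only in special cases (see [OW02], [DuM15]).

Two finiteness theorems were obtained recently. Eteve [E26] shows that a fixed root datum gives only finitely many unipotent decomposition matrices. The proof of Donovan's conjecture [O26] bounds decomposition numbers in terms of the order of the defect group. Neither gives a uniform bound when $n$ and $\ell$ grow together. Yet for cyclic defect groups all decomposition numbers are $0$ or $1$. Uniform bounds are also known for blocks of small weight of Hecke algebras of type $A$ ([R96], [F08]) and for one family of blocks of weight $2$ of symplectic and orthogonal groups [DN21].

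We prove that, for unitary and linear groups, \emph{decomposition numbers are bounded in terms of the rank of the defect group alone} (see Theorem~\ref{Main}). This holds for all blocks and all non-defining primes. For $\GU_n(q)$ we also bound the lengths of the reductions of irreducible characters, and we get a bound on Cartan invariants which is linear in the order of the defect group. General linear groups are treated along the way, since they occur in centralizers. The other classical types are not considered here.

The new ingredient is Theorem~\ref{Pos}: a unipotent Brauer character of $\GU_n(q)$, seen as a symmetric function, is non-negative at $(x_1,-x_2,x_3,\dots)$ whenever $x_1>x_2>\dots>0$. It comes from totally non-negative matrices and from the tilting representations of Eteve and Zhu, whose use for decomposition numbers goes back to a conjecture of Dudas and Malle. It gives our bound for certain well-spaced abacus configurations. We reach the others through Weil representations and exchanges of runners. Such exchanges are due to Scopes [Sc91], see also [CR08] and [DVV19]. The point here is that, along arbitrarily long sequences of exchanges, only boundedly many cause any loss.

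\section{Notations and background}

The constants implied by $O(\cdot)$ are absolute. The \emph{rank} of an $\ell$-group is the largest rank of its elementary abelian subgroups. The \emph{length} of a character is the number of its irreducible Brauer constituents, counted with multiplicities.

\subsection{Unipotent characters and symmetric functions}
Let $\ep=\pm1$ and $G_n=\GL_n(\ep q)$, where $\GL_n(-q)$ means $\GU_n(q)$. Put $\dd=1$ if $\ep=1$ and $\dd=2$ if $\ep=-1$.

Let $\Lambda$ be the ring of real symmetric functions [M95], and let $g^\perp$ be the adjoint of multiplication by $g$. We identify the span of the unipotent characters of $G_n$ with the part of degree $n$ of $\Lambda$. The identification is the isometry sending $\ep_{\bf G}\ep_{\bf T}\Lu_{\bf T}^{\bf G}(1)$ to the power sum $p_\rho$ when $\bf T$ has type $\rho$. The unipotent characters are then $\chi_\la=\pm s_\la$ ([DM91]~\S15.4). Our labels are the transposes of the usual ones: $\chi_{(n)}$ is the Steinberg character and $\chi_{(1^n)}$ is trivial.

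Lusztig induction, multiplied by its usual sign, becomes the product of $\Lambda$. In particular, Harish-Chandra induction of $\chi\otimes1$ from $G_n\times\GL_1(q^\dd)$ gives $p_\dd\chi$. We write $\|\sum c_\la\chi_\la\|=\sum|c_\la|$.

\subsection{Unipotent blocks}\label{Blocks}
Let $\ell\nmid q$ be a prime and $e$ the order of $\ep q$ modulo $\ell$. Two unipotent characters of $G_n$ are in the same block if and only if their labels have the same $e$-core. If the $e$-weight is $w$, the defect groups are isomorphic to the Sylow $\ell$-subgroups of $G_{ew}$, so have rank at least $w$ ([FS82], [Br86]).

The unipotent characters form a basic set of these blocks, and the irreducible Brauer characters can be labelled by partitions so that
\begin{equation}\label{Tri}
d_{\mu\mu}=1,\qquad d_{\la\mu}\neq0\ \Rightarrow\ \la\unrhd\mu
\end{equation}
for the dominance order ([Di85], [Ge91]). Put $P_\mu=\sum_\la d_{\la\mu}\chi_\la$ and let $(L_\mu)$ be the dual basis of $\Lambda$. Then $\chi_\la=\sum_\mu d_{\la\mu}L_\mu$, and $L_\mu-\chi_\mu$ is a combination of $\chi_\la$'s in the same block with $\la\lhd\mu$. A sum of $P_\mu$'s is called \emph{projective}, and those $P_\mu$'s are its \emph{summands}. Projective elements are the unipotent parts of projective characters.

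Any irreducible character $\chi$ of a unipotent block is $\pm\Lu_{\bf L}^{\bf G}(\hat t\psi)$. Here $t$ is an $\ell$-element with centralizer $G_{n_0}\times\prod_i\GL_{n_i}((\ep q)^{d_i})$, the linear character $\hat t$ has $\ell$-power order, and $\psi$ is unipotent ([DM91]~13.25). The first factor belongs to the eigenvalue $1$. The $d_i$'s are the lengths of the orbits of the other eigenvalues under $x\mapsto x^{\ep q}$, and are multiples of $e$. So $\chi$ is given by a partition $\nu$ of $n_0$ and a datum $\tau$ made of these orbits and partitions $\nu_i$ of the $n_i$'s. Every pair $(\nu,\tau)$ occurs for some $n$.

By transitivity of Lusztig induction, $\chi$ agrees with $\chi_\nu g_\tau$ on $\ell$-regular elements, where $g_\tau=\pm\prod_is_{\nu_i}[p_{d_i}]$ (plethysm) with a sign depending only on $\tau$. Therefore
\begin{equation}\label{NonU}
d_{\chi\mu}=\lan\chi_\nu,g_\tau^\perp P_\mu\ran .
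\end{equation}
The function $g_\tau$ is a combination of power sums $p_{e\rho}$ whose coefficients have absolute values of sum at most $1$, by the Cauchy--Schwarz inequality for characters of symmetric groups. A partition of weight $w$ has $w$ rim hooks of length divisible by $e$. So the Murnaghan--Nakayama rule gives
\begin{equation}\label{Fact}
\|g_\tau^\perp P_\mu\|\leq w!\,\|P_\mu\|\qquad\hbox{for $\mu$ of weight $w$.}
\end{equation}

\subsection{The abacus}
A \emph{$\beta$-set} of $\la$ is any translate $B$ of $\{\la_i-i\mid i\geq1\}$ in $\Z$. We write $\chi_B$, $P_B$, $L_B$ accordingly, using one copy of $\Lambda$ for each translation. Elements of $B$ are \emph{beads}, the other integers are \emph{gaps}, and classes modulo $e$ are \emph{runners}. ``Above'' means larger. A runner is \emph{flush} if it has no bead above a gap.

The core of $B$ is reached by $w$ moves of a bead from some $p+e$ to $p$. The multiset of these $w$ integers $p$ is the multiset of \emph{nodes} of $B$. The multiplicity of $p$ is the number of beads above $p$ on its runner, minus the same number for the core. It is non-zero if and only if that runner has a bead above $p$ and a gap at or below $p$.

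We number the runners and record a core by its \emph{tops} $x_1,\dots,x_e$, where $x_a$ is the highest bead of the core on runner $a$. Thus $a$ is flush in $B$ if and only if $x_a$ is not a node of $B$.

For the rest of this section, assume $e\geq2$ and $\gcd(\dd,e)=1$. For $i\in\Z/e\Z$, let $f_i\chi_B$ be the sum of the $\chi_{B'}$'s obtained by moving a bead $p\equiv i$ to a gap $p+\dd$. Let $f_i^*$ be its adjoint. The divided power $f_i^{(m)}=f_i^m/m!$ moves $m$ beads in all possible ways. The operators $f_i,f_i^*$ define an action of $\mathfrak{sl}_2$.

\begin{defi}\label{Exch}
Suppose $x_a+\dd-x_c=me$ with $m\in\Z$. The \emph{exchange of $a$ with $c$} replaces $(x_a,x_c)$ by $(x_a+\dd,x_c-\dd)$, so the two runners trade places and keep their numbers. Its operator is $T=f_i^{(m)}$ if $m\geq0$ and $T=f_i^{*(-m)}$ if $m\leq0$, where $i\equiv x_a$.

\emph{Level} $j$ is the pair of positions $\{x_a+je,\,x_a+je+\dd\}$. The tops of $a$ and $c$ are on levels $0$ and $-m$. For $B$ with the given core, let $\al$ (resp.\ $\ga$) be the number of levels having a bead only on $a$ (resp.\ only on $c$). Then $\al-\ga=m$. The exchange is \emph{regular} at $B$ if $\al\ga=0$, and \emph{singular} otherwise.
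\end{defi}

The inverse exchange has operator $T^*$.

\begin{lemm}\label{Ex}
(i) The divided powers of $f_i$ and $f_i^*$ preserve projective elements, preserve sums of $L_B$'s, and commute with the $g_\tau^\perp$'s.

(ii) Keep the above notation, with $B$ of weight $w$. Each term of $T\chi_B$ has the same number of nodes as $B$ on each level. If the exchange is singular at $B$, then $|m|<w$ and $T\chi_B$ has at most $2^w$ terms.

(iii) If it is regular at $B$, then $T\chi_B=\chi_{B'}$ and $TL_B=L_{B'}$, where $B'$ is obtained by swapping the contents of the two positions of each level.
\end{lemm}

\begin{proof}
(i) One has $p_\dd=\sum_if_i$. Indeed the signs in the Murnaghan--Nakayama rule must disappear, since Harish-Chandra induction yields characters. Distinct $i$ lead to distinct cores. So $f_i$ and $f_i^*$ are block components of Harish-Chandra induction and restriction, and they preserve projective elements. The divided powers do too, being integral. The claim on the $L_B$'s follows by adjunction. Finally $p_{je}^\perp$ preserves cores, and it commutes with $p_\dd$ and $p_\dd^\perp$ since $e\nmid\dd$.

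(ii) Write $u_+=\max(u,0)$. The number of nodes on level $j$ is the number of beads on higher levels minus $(-j)_++(-m-j)_+$. This is unchanged by $T$. If instead one moves $\ga$ beads from $c$ to $a$ inside their levels, the tops go to levels $\ga$ and $-\al$. The number of nodes on level $j$ then drops by
\begin{equation}\label{Drop}
(\ga-j)_++(-\al-j)_+-(-j)_+-(\ga-\al-j)_+\ \geq0 .
\end{equation}
These numbers add up to $\al\ga$, so $\al\ga\leq w$. In the singular case one gets $1\leq\al,\ga\leq w$, whence our claims.

(iii) The first equality is clear. By symmetry assume $\ga=0$, so that $f_i^*\chi_B=0=f_i\chi_{B'}$. By (i), $f_i^*$ kills $L_B$ and $f_i$ kills every constituent $L'$ of $\chi_{B'}$. The representation theory of $\mathfrak{sl}_2$ gives $T^*TL_B=L_B$ and $TT^*L'=L'$. Now $TL_B$ is a sum of such $L'$, none of which is killed by $T^*$. So $TL_B$ is a single $L_{B''}$, and $B''\unlhd B'$. On the other hand $\lan L_{B''},\chi_{B'}\ran=\lan L_B,\chi_B\ran=1$, so $B'\unlhd B''$.
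\end{proof}

\section{Tilting representations and total positivity}

Let $W=\mathfrak S_n$, with length function $l$ and longest element $v_0$. For $v\in W$, let ${\bf T}_v$ be a torus of type $v$ with regard to a maximally split one. Then $(-1)^{l(v)}\Lu_{{\bf T}_v}^{\bf G}(1)=p_\rho$, where $\rho$ is the cycle type of $v$ if $\ep=1$ and of $vv_0$ if $\ep=-1$. For a composition $a$ of $n$, let $c_a\in\Z W$ be the sum of the elements of the Young subgroup $W_a$.

We use the following case of a theorem of Eteve ([E24b]~\S1.2), also found by Zhu [Z25].

\begin{theo}\label{Tilt}
If $c_{a_1}\cdots c_{a_h}=\sum_vt_vv$, then $\sum_vt_v(-1)^{l(v)}\Lu_{{\bf T}_v}^{\bf G}(1)$ is projective.
\end{theo}

Here is the translation. The theorem says that the character functor sends tilting sheaves on the horocycle stack to projective modules. It sends the standard sheaf attached to $v$ to the unipotent block part of ${\rm R}\Gamma_c(Y(\dot v),\overline\F_\ell)[l(v)]$. A unipotent free monodromic tilting sheaf gives a tilting sheaf on that stack, with the same standard multiplicities ([E24b]~\S\S2.2--2.3). The free monodromic tilting sheaf attached to the longest element of $W_a$ has multiplicities $c_a$. A convolution of such sheaves is tilting, and the multiplicities multiply in $\Z W$ (see [BeR22], [E24a]). None of this requires a condition on $\ell$.

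\begin{theo}\label{Pos}
Let $y_1,\dots,y_k$ be real numbers such that $y_i$ has sign $\ep^{i-1}$ and $|y_1|>\dots>|y_k|>0$. Then $L_\mu(y_1,\dots,y_k)\geq0$ for every partition $\mu$.
\end{theo}

\begin{proof}
Assume first $\ep=-1$, and let $J$ be the antidiagonal permutation matrix of size $k$. By Holtz [H05], the sequences $y$ in the statement are exactly the spectra of the symmetric anti-bidiagonal matrices with positive entries on their two antidiagonals. So $y$ is the spectrum of $Jg$, where $g$ is bidiagonal with positive entries. Such a $g$ is the product of a positive diagonal matrix and of matrices $1+uE_{i,i\pm1}$ with $u>0$.

Let $(b_i)$ be the basis of $\R^k$. The weight space $M^a$ of $(\R^k)^{\otimes n}$ is generated over $\R W$ by $b_a=b_1^{\otimes a(1)}\otimes\dots\otimes b_k^{\otimes a(k)}$. Identify it with $\R Wc_a$ by $b_a\mapsto c_a$. For each of the above factors of $g$, the component $M^a\to M^{a'}$ sends $b_a$ to a non-negative multiple of the sum of the $W_a$-orbit of $b_{a'}$. So it is right multiplication by a non-negative multiple of $c_{a'}$. Likewise $J$ acts by right multiplication by $v_0$.

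Hence the component $M^a\to M^a$ of $Jg$ is right multiplication by a non-negative combination of elements $c_ac_{a_1}\cdots c_{a_h}v_0$ of $c_a\R Wc_a$. Let $\zeta^\la$ be the irreducible character of $W$ labelled by $\la$. Such an element has trace $\zeta^\la(c_ac_{a_1}\cdots c_{a_h}v_0)$ on the multiplicity space of $\zeta^\la$ in $M^a$. By Schur--Weyl duality, $\sum_{\la\vdash n}s_\la(y)s_\la$ is therefore a non-negative combination of functions
$$\sum_{\la\vdash n}\zeta^\la(c_ac_{a_1}\cdots c_{a_h}v_0)\,s_\la .$$
These are projective by Theorem~\ref{Tilt}. Taking the scalar product with $L_\mu$ gives our claim.

When $\ep=1$, take $g$ diagonal and omit $J$ and $v_0$.
\end{proof}

\begin{rema}
For $\GU_3(q)$ one has $\chi_{(2,1)}=-s_{(2,1)}$. With $d=d_{(3),(2,1)}$ one finds $L_{(3)}(x,-y)=(x-y)(x^2+y^2-dxy)$. So Theorem~\ref{Pos} gives $d\leq2$, the bound of [OW02].
\end{rema}

\section{Weil representations}

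The following is a unitary counterpart of one half of James's removal rule [J81].

\begin{prop}\label{Col}
Let $P=\sum_{\la\vdash n} m_\la\chi_\la$ be projective, and assume that every $\la$ with $m_\la\neq0$ has exactly $h$ rows. Then $\sum_\la m_\la\chi_{\la-(1^h)}$ is projective.
\end{prop}

\begin{proof}
Let $n'=n-h$. For $(g,g')\in G_n\times G_{n'}$ put $\omega(g,g')=(\ep q)^{d}$, where $d$ is the dimension of the space of matrices $X$ over $\F_{q^\dd}$ with $g'X=Xg$.

Let $\mathcal O$ be a large enough $\ell$-adic ring. Then $\ep^{nn'}\omega$ is the character of an $\mathcal O$-lattice $M$ such that $\End_{\mathcal O}(M)$ is a direct summand of a permutation module. For $\ep=1$, take the permutation module on matrices. For $\ep=-1$, restrict the Weil representation of $\GU_{nn'}(q)$, which exists for all $q$ ([G77]~3.3, 4.9.2). It extends an irreducible representation of a Heisenberg group $E$ of order prime to $\ell$. So $\End_{\mathcal O}(M)$ is a block of $\mathcal OE$, with the action by conjugation.

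Writing $\Lu$ for Lusztig induction from $G_j\times G_{n-j}$ or $G_j\times G_{n'-j}$, one has
\begin{equation}\label{Weil}
\omega=\sum_{j=0}^{n'}\ep^j\sum_{\theta\in{\rm Irr}(G_j)}\Lu(\theta\otimes1)\otimes\Lu(\overline\theta\otimes1).
\end{equation}
This formula goes back to [Sr79], and we recall why it holds for all $q$. The right side at $(g,g')$ is
$$\sum_{j,x}\ep^j|{\rm C}_{G_j}(x)|\ \Lu({\bf1}_x\otimes1)(g)\ \Lu({\bf1}_x\otimes1)(g'),$$
where $x$ ranges over the classes of $G_j$, with characteristic functions ${\bf1}_x$. The three factors, and $\omega(g,g')$, are products over the orbits of eigenvalues. An orbit of length $u$ contributes the value at $(\ep q)^u$ of a polynomial independent of $\ep$. For the induced functions this is a sum of Hall polynomials ([M95]~IV, [TV07]~\S4). So (\ref{Weil}) reduces to polynomial identities, which can be checked for $\ep=1$. There it counts homomorphisms of $\F_q[t]$-modules according to the isomorphism type of their image.

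Let $\Pi$ be the projective character in unipotent blocks whose unipotent part is $P$. Put $\Pi_j=\sum_\theta\lan\Lu(\theta\otimes1),\Pi\ran\,\overline\theta$. Lusztig restriction respects Lusztig series, and it preserves vanishing on $\ell$-singular elements by the character formula ([DM91]~12.2). So $\Pi_j$ is a combination of projective characters in unipotent blocks of $G_j$. By (\ref{Tri}) it is determined by its unipotent part, which is $\pm s_{(1^{n-j})}^\perp P$. This is zero for $j<n'$.

Let $N$ be the $G_{n'}$-lattice of $G_n$-homomorphisms from a projective lattice affording $\Pi$ to $M$. By (\ref{Weil}) its character is $\pm\Pi_{n'}$, which vanishes on $\ell$-singular elements. Now $N$ is a summand of a sum of copies of $M$. So the restriction of $N\otimes N^*$ to a Sylow $\ell$-subgroup is a permutation module, and its character shows that it is free. Then $N$ is projective, being a summand of $N\otimes N^*\otimes N$.

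By Pieri's rule the unipotent part of its character is $\sum\pm m_\la\chi_{\la-(1^h)}$. All signs are $+$ since $N$ is a module.
\end{proof}

\section{Bounding decomposition numbers}

To control rows as well as columns of decomposition matrices, we need a distance between $\beta$-sets. It is a variant of the labelling by modified arm lengths in [CMT17].

\begin{defi}
Assume $\gcd(\dd,e)=1$ and fix a core with tops $x_1,\dots,x_e$. For $p\in\Z$, let
$$z(p)=\ep^p\,|\{c\mid x_c\geq p,\ x_c\equiv p \bmod\dd\}| .$$
For $B$ with that core, let $Z(B)$ be the multiset of values of $z$ at the nodes of $B$, completed by infinitely many zeros. The \emph{distance} from $B$ to $B'$ is the least $R$ such that some bijection $Z(B)\to Z(B')$ moves no element by more than $R$.

For $Q$ projective, let $\Supp(Q)$ be the set of $B'$ such that $\chi_{B'}$ occurs in some $g_\tau^\perp Q$.
\end{defi}

Note that $z$ is injective on tops, and that $B\in\Supp(P_B)$. By (\ref{NonU}), $\Supp(Q)$ contains $\Supp(P_B)$ for each summand $P_B$ of $Q$.

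The key statement is the next one, whose proof occupies \S5.

\begin{theo}\label{Key}
Assume $\gcd(\dd,e)=1$. If $B$ has weight $w\geq1$, then $\|P_B\|\leq2^{O(w^5)}$ and $\Supp(P_B)$ has diameter $O(w^4)$.
\end{theo}

We first deduce the case of unipotent blocks, with no condition on $e$.

\begin{theo}\label{Unip}
Consider a unipotent block of $G_n$ of weight $w\geq1$ with defect group $D$. Its irreducible characters $\chi$ have length at most $2^{O(w^5)}$, and $\sum_\chi d_{\chi\mu}\leq2^{O(w^5)}|D|$ for each $\mu$.
\end{theo}

\begin{proof}
Assume first $\gcd(\dd,e)=1$, and let $\chi$ correspond to $(\nu,\tau)$. Each $d_{\chi B}$ is at most $2^{O(w^5)}$ by (\ref{NonU}), (\ref{Fact}) and Theorem~\ref{Key}. If $d_{\chi B}\neq0$, then $B$ is within distance $R=O(w^4)$ of the $\beta$-set of $\nu$ with the same core. The tops of the non-flush runners of $B$ are nodes. So those runners lie in a set of at most $K=(w+1)(2R+1)$ runners which depends only on $\nu$. There are at most $(2K)^w$ multipartitions of $w$ with $K$ components. This bounds the number of such $B$, hence the length of $\chi$.

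Assume now $\ep=-1$ and $e$ even, so that $q^2$ has order $e/2$. By [GH97]~\S8, the unipotent decomposition matrix is block diagonal, with diagonal blocks the matrices of groups $\GL_a(q^2)\times\GL_b(q^2)$. For a given $2$-core, $\chi_\la$ corresponds to $\chi_{\la^0}\otimes\chi_{\la^1}$, where $(\la^0,\la^1)$ is the $2$-quotient. The $e/2$-weights of $\la^0$ and $\la^1$ add up to $w$. So again $\|P_\mu\|\leq2^{O(w^5)}$.

In this correspondence $p_{2d}$ acts as $p_d\otimes1+1\otimes p_d$, by the Murnaghan--Nakayama rule. Each orbit in $\tau$ is the union of two orbits of $x\mapsto x^{q^2}$, and we choose one of them. By the Littlewood--Richardson rule, $g_\tau$ then acts as a sum of at most $2^ww!$ terms $g_{\tau'}\otimes g_{\tau''}$, where $\tau',\tau''$ are data for general linear groups over $\F_{q^2}$. So the row of $\chi$ is a sum of at most $2^ww!$ rows of characters $\chi'\otimes\chi''$, in unipotent blocks of total weight $w$. The first case bounds their lengths.

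In both cases, $g_\tau^\perp P_\mu\neq0$ forces $g_\tau$ to have degree at most $ew$. Such a $\tau$ is given by a class of $\ell$-elements of $G_{ew}$ and by the partitions $\nu_i$. This leaves at most $2^w|D|$ choices, and (\ref{Fact}) gives the second claim.
\end{proof}

Jordan decomposition now gives our main result.

\begin{theo}\label{Main}
There is an absolute constant $C$ with the following property. Let $\SU_n(q)\leq H\leq\GU_n(q)$ or $\SL_n(q)\leq H\leq\GL_n(q)$. Let $\ell\nmid q$, and let $b$ be an $\ell$-block of $H$ with defect group $D$ of rank $r$.

(i) All decomposition numbers of $b$ are at most $2^{Cr^5}$.

(ii) If $H=\GU_n(q)$ or $\GL_n(q)$, every irreducible character of $b$ has length at most $2^{Cr^5}$, and every row of the Cartan matrix of $b$ has sum at most $2^{Cr^5}|D|$.
\end{theo}

\begin{proof}
One may assume $r\geq1$.

(ii) Centralizers of semi-simple elements are Levi subgroups. So by [BoR03]~11.8, $b$ is Morita equivalent over $\mathcal O$ to a unipotent block of a product of general linear and unitary groups. The two blocks have isomorphic defect groups ([FS82], [Br86]). The weights $w_i$ of the factors therefore satisfy $\sum w_i\leq r$, so $\sum w_i^5\leq r^5$. We conclude by Theorem~\ref{Unip}, since the row of a Brauer character $\varphi$ in the Cartan matrix has sum $\sum_\chi d_{\chi\varphi}\,{\rm length}(\chi)$.

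(i) Let $\chi$ be in $b$ and let $\widetilde\chi\in{\rm Irr}(G_n)$ lie above it. The block of $\widetilde\chi$ has a defect group meeting $H$ in $D$ ([N98]~9.26). Since $G_n/H$ is cyclic, that group has rank at most $r+1$. For the same reason, irreducible Brauer characters of $G_n$ restrict to $H$ without multiplicities ([N98]~\S8). So each $d_{\chi\varphi}$ is at most the length of $\widetilde\chi$. Now apply (ii) and enlarge $C$.
\end{proof}

\begin{rema}
We have not tried to optimize the exponent $5$. Some dependence on $r$ is necessary, since the decomposition numbers of $\GU_n(q)$ for $\ell\mid q+1$ are unbounded [DuM15].
\end{rema}

\section{Proof of Theorem~\ref{Key}}

Fix $w\geq1$. A \emph{marked core} is a core together with a set $S$ of runners such that $1\leq|S|\leq w$. It is \emph{separated} if $x_a-x_c>we$ for all $a\in S$ and $c\notin S$.

Let $X$ be the set of $\beta$-sets of weight $w$ with that core which are flush outside $S$. One has $|X|\leq(2w)^w$. We call the marked core \emph{$K$-bounded} if each $P_B$ with $B\in X$ lies in $\R X:=\sum_{B'\in X}\R\chi_{B'}$ and has norm at most $K$.

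For this it suffices that $\R X$ be spanned by projective elements of norm at most $K$. Indeed their summands lie in $\R X$, so have labels in $X$. By dimension, all those labels occur.

\medskip\noindent{\bf Step 1.} {\sl The size of $S$ and the classes modulo $\dd$ of the marked tops being prescribed, some separated marked core is $2^{O(w^5)}$-bounded.}

\smallskip
Let $S=\{1,\dots,s\}$ and $r_a=\lfloor(a-1)e/s\rfloor$. Take $x_a=r_a+h_ae$, where $h_a\in\{w,w+1\}$ is chosen to give the prescribed class. Take the unmarked tops in $[-e,-1]$. This core is separated. It contains all negative integers and $k\leq w(w+2)$ others.

Among the $\beta$-sets of weight $w$ with this core, those in $X$ are the ones containing all negative integers. In other words, their partitions have at most $k$ rows. So $P_B\in\R X$ for $B\in X$, by (\ref{Tri}).

The non-negative beads of the elements of $X$ lie in
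$$\Omega=\{r_a+je\mid a\in S,\ 0\leq j\leq2w+1\}.$$
This set has $M\leq2w(w+1)$ elements. They are less than $N=(2w+2)e$ and at least $e/2s$ apart. Put $t=2^{1/NM}$. The numbers $t^p$, for $p\in\Omega$, lie in $[1,2]$ and are at least $\eta=1/(8w(w+1)M)$ apart. Note that $\eta$ does not depend on $e$.

Let $g=\sum_{p\in\Omega}g_pY^p$ be a real polynomial. Fix $p\in\Omega$ and write
$$\prod_{p'\in\Omega\setminus\{p\}}\frac{Y-t^{p'}}{t^p-t^{p'}}=\sum_{j<M}a_jY^j .$$
Then $\sum|a_j|\leq(3/\eta)^M$. For $\sigma=\pm1$ and $u\geq0$ one has $\sum_ja_j\,g(\sigma t^{u+j})=\sigma^pt^{up}g_p$. Hence
\begin{equation}\label{Lag}
\max_{0\leq j<M}|g(\sigma t^{u+j})|\geq(\eta/3)^M|g_p| .
\end{equation}

Let $\Delta$ be the Vandermonde determinant in $k$ variables, and let $B\in X$. By the bialternant formula, $\Delta L_B$ is a polynomial with all exponents in $\Omega$, and one of its coefficients is $\pm1$. Applying (\ref{Lag}) to each variable in turn, one finds a point $y$ with
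$$y_i=\ep^{i-1}t^{u_i},\qquad(k-i)M\leq u_i<(k-i+1)M,\qquad|\Delta(y)L_B(y)|\geq(\eta/3)^{Mk}.$$
Since $|y_i|^p\leq2^k$ for $p\in\Omega$, one has $|\Delta(y)\chi_{B'}(y)|\leq k!\,2^{k^2}$ for all $B'\in X$. Theorem~\ref{Pos} applies to $y$ and gives $0\leq d_{B'B}L_B(y)\leq\chi_{B'}(y)$. Therefore
$$d_{B'B}\leq k!\,2^{k^2}(3/\eta)^{Mk}\leq2^{O(w^5)} .$$
Summing over $B'\in X$ gives our claim.

\smallskip
If $e=1$, then $X$ contains all partitions of $w$ and $|z|\leq1$, so the theorem is proved. We assume $e\geq2$ from now on.

\medskip\noindent{\bf Step 2.} {\sl Every separated marked core is $2^{O(w^5)}$-bounded.}

\smallskip
Let $x,x'$ be separated for the same $S$, with $x_a\equiv x'_a\equiv\kappa_a\bmod\dd$ for all $a$. The integers $u_a=(x_a-\kappa_ae)/\dd$ are distinct modulo $e$. Such tuples $(u_a)$ with a given sum label the alcoves of the affine symmetric group, and exchanges are the crossings of walls. An exchange as in Definition~\ref{Exch} crosses the wall $x_a-x_c=me$.

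Translate $x'$ by a multiple of $\dd$ so that the sums agree. This changes no partition. Then join $x$ to $x'$ by a minimal gallery. It crosses only the walls separating $x$ from $x'$, and each of them once. There are three kinds of exchanges along it.

An exchange of two unmarked runners is regular on $X$, since both are flush. An exchange between a marked and an unmarked runner has $|m|>w$, so it is regular by Lemma~\ref{Ex}.(ii). In these two cases $T$ maps $X$ bijectively to the next set $X$.

For an exchange of two marked runners, $T$ is an isomorphism from $\R X$ to the next $\R X$, these being opposite weight spaces of a finite dimensional $\mathfrak{sl}_2$-module. It preserves norms if $|m|\geq w$, and multiplies them by at most $2^w$ otherwise. The second case occurs at most $w^3$ times.

So if $x$ is $K$-bounded, then $x'$ is $2^{w^4}K$-bounded. If moreover $x$ and $x'$ had the same marked tops, no two marked runners are exchanged and $x'$ is $K$-bounded.

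It remains, when $\dd=2$, to change the parity of an unmarked top $x_c$. By the above, one may lower $x_c$ by a large multiple of $2e$ without changing $K$. Then $x_c+e$ is the lowest gap of every $B\in X$, so all these partitions have the same number of rows. Filling that gap removes the first column and replaces $x_c$ by $x_c+e$. By Proposition~\ref{Col}, this sends the $P_B$'s to projective elements of the same norms spanning the new $\R X$. So the new marked core is $K$-bounded.

Since $K$ is unchanged, this can be done for any number of unmarked runners. Step~1 now gives our claim.

\medskip
Call a sequence of exchanges \emph{upward} if each is the exchange of a marked runner $a$ with an unmarked runner $c$, in that order. Let $T_1,\dots,T_N$ be their operators. A \emph{path} is a sequence $B_0,\dots,B_N$ of $\beta$-sets of weight at most $w$, with the successive cores, such that $\chi_{B_i}$ occurs in $T_i\chi_{B_{i-1}}$. The $B_i$'s need not be flush outside $S$.

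\medskip\noindent{\bf Step 3.} {\sl Along a path of an upward sequence, at most $4w^3$ exchanges are singular, and the distance from $B_0$ to $B_N$ is at most $6w^3$. There are at most $2^{4w^4}$ paths with a given last term.}

\smallskip
For $y\in\Z$, let $n_>(y)$ (resp.\ $n_\geq(y)$) be the number of nodes $p\equiv y\bmod\dd$ with $p>y$ (resp.\ $p\geq y$). At each point of the path, put
$$\Phi=\sum_{a\in S}\ \sum_{|j|<w}\bigl(n_>(x_a+je)+n_\geq(x_a+je)\bigr),\qquad\hbox{so that } 0\leq\Phi\leq4w^3 .$$

Consider an exchange of $a$ with $c$. By Lemma~\ref{Ex}.(ii), nodes move only inside levels. The two positions of a level are consecutive in their class modulo $\dd$. So the terms of $\Phi$ belonging to the other marked runners do not change. The point $x_a+je$ goes from the lower to the upper position of level $j$. Hence $n_>(x_a+je)$ drops by the number of nodes of $c$ on level $j$ before the exchange. Likewise $n_\geq(x_a+je)$ drops by that number after the exchange.

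Thus $\Phi$ never increases. Call the exchange \emph{quiet} if $\Phi$ is unchanged. All but at most $4w^3$ exchanges are quiet.

We show that a quiet exchange is regular, and that $a$ then has no node on level $-m$. If $|m|\geq w$, regularity is Lemma~\ref{Ex}.(ii). Moreover a node of $a$ on level $-m$ would force nodes on all levels between $0$ and $-m$, which are too many.

Suppose $|m|<w$. Then $c$ has no node at its top, before or after, so it is flush both times. Since each level keeps its number of beads, the contents of the two runners have been swapped. But the operator moves beads in one direction only, so $\al\ga=0$. A node of $a$ on level $-m$ would give a bead of $a$ above that level and a gap at or below it. As $c$ is flush, this would imply $\al\ga\neq0$.

This bounds the number of singular exchanges. Read backwards, a path can branch only at a singular exchange, and in at most $2^w$ ways. This bounds the number of paths.

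Define $z^\circ$ like $z$, but counting only unmarked tops, so that $|z-z^\circ|\leq w$. In any exchange, matching the nodes level by level changes their values of $z^\circ$ by at most $1$. In a quiet exchange, let the nodes follow their runners. Only a node of $a$ on level $-m$ could then pass an unmarked top in its class modulo $\dd$, and there is no such node. So the distance from $B_0$ to $B_N$ is at most $4w^3+2w\leq6w^3$.

\medskip\noindent{\bf Step 4.} {\sl Induction on the weight.}

\smallskip
Let $K(w)$ and $R(w)$ be the suprema of $\|P_B\|$ and of the diameter of $\Supp(P_B)$, for $B$ of weight at most $w$. One has $K(0)=1$ and $R(0)=0$.

Let $B$ have weight $w$ and mark its non-flush runners. Adding $\dd$ permutes the runners cyclically. So unless all runners are marked, in which case the core is separated, an upward exchange is available. Perform such exchanges, carrying $B$ along, until the core is separated or an available upward exchange is singular.

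This process stops. Indeed, no wall between two marked runners or two unmarked runners is crossed, so the differences of tops inside each group stay bounded. Meanwhile the sum of the marked tops increases and the sum of all tops is constant.

Let $B_1$ be the $\beta$-set reached and $T$ the product of the operators. Lemma~\ref{Ex}.(iii) gives $TL_B=L_{B_1}$, so $P_B$ is a summand of the projective element $T^*P_{B_1}$. Since $T^*$ commutes with the $g_\tau^\perp$'s, every element of $\Supp(P_B)$ starts a path ending in $\Supp(P_{B_1})$. By Step~3,
\begin{equation}\label{Back}
\|P_B\|\leq2^{4w^4}\|P_{B_1}\|,\qquad{\rm diam}\,\Supp(P_B)\leq{\rm diam}\,\Supp(P_{B_1})+12w^3 .
\end{equation}

Assume the core of $B_1$ is separated. Then $\|P_{B_1}\|\leq2^{O(w^5)}$ by Step~2. The $g_\tau^\perp$'s only move beads down their runners, so all elements of $\Supp(P_{B_1})$ are flush outside $S$. Their nodes lie above all unmarked tops, hence satisfy $|z|\leq w$. The diameter is at most $2w$.

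Assume instead that the exchange of $a\in S$ with $c\notin S$ is singular at $B_1$. Since $c$ is flush, the $\ga$ levels with a bead only on $c$ are below the $\al$ levels with a bead only on $a$. Move those $\ga$ beads to $a$. By (\ref{Drop}) this gives a $\beta$-set $B_2$ of weight $w-\al\ga<w$.

Put $F=f_i^{(\ga)}$ with $i\equiv x_a$. Then $F\chi_{B_2}$ contains $\chi_{B_1}$ once, by moving the lowest $\ga$ movable beads. Its other terms are lexicographically larger. So $\lan F\chi_{B_2},L_{B_1}\ran=1$. Expanding $\chi_{B_2}$ in the basis $(P_\mu)$, one sees that $P_{B_1}$ is a summand of $FP_{B_3}$ for some $B_3$ in the block of $B_2$.

For a $\beta$-set in that block, the numbers $\al',\ga'$ of Definition~\ref{Exch} satisfy $\al'-\ga'=\al+\ga\leq w+1$ and $\al'\ga'<w$. Hence $\al'\leq w+1$, and
$$\|P_{B_1}\|\leq2^{w+1}K(w-1).$$

Each element of $\Supp(P_{B_1})$ occurs in the image by $F$ of an element of $\Supp(P_{B_3})$. The effect of $F$ is to move nodes inside levels and to add new ones. The number added on level $j$ is given by (\ref{Drop}), whatever the $\beta$-set. Only the tops of $a$ and $c$ change. So the value of $z$ at an old node changes by at most $2$, and its values at new nodes on the same level differ by at most $2$. The diameter of $\Supp(P_{B_1})$ is thus at most $R(w-1)+4$.

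With (\ref{Back}) we obtain
\begin{align*}
K(w)&\leq2^{4w^4}\max\bigl(2^{O(w^5)},\ 2^{w+1}K(w-1)\bigr),\\
R(w)&\leq12w^3+\max\bigl(2w,\ R(w-1)+4\bigr).
\end{align*}
Therefore $K(w)\leq2^{O(w^5)}$ and $R(w)=O(w^4)$, which is Theorem~\ref{Key}. \qed

\section*{References.}
{\small\parindent0pt\parskip3pt

[BeR22] R. Bezrukavnikov and S. Riche, A topological approach to Soergel theory, in {\it Representation theory and algebraic geometry}, Birkh\"auser, 2022.

[BoR03] C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, {\sl Publ. Math. IH\'ES} {\bf97} (2003).

[Br86] M. Brou\'e, Les $\ell$-blocs des groupes $\GL(n,q)$ et ${\rm U}(n,q^2)$ et leurs structures locales, {\sl Ast\'erisque} {\bf133--134} (1986).

[C13] M. Cabanes, On Jordan decomposition of characters for $\SU(n,q)$, {\sl J. Algebra} {\bf374} (2013).

[CMT17] J. Chuang, H. Miyachi and K. M. Tan, Parallelotope tilings and $q$-decomposition numbers, {\sl Adv. Math.} {\bf321} (2017).

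[CR08] J. Chuang and R. Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, {\sl Ann. of Math.} {\bf167} (2008).

[DM91] F. Digne and J. Michel, {\it Representations of finite groups of Lie type}, Cambridge, 1991.

[Di85] R. Dipper, On the decomposition numbers of the finite general linear groups I, II, {\sl Trans. Amer. Math. Soc.} {\bf290}, {\bf292} (1985).

[DuM15] O. Dudas and G. Malle, Decomposition matrices for low-rank unitary groups, {\sl Proc. London Math. Soc.} {\bf110} (2015).

[DN21] O. Dudas and E. Norton, Decomposition numbers for the principal $\Phi_{2n}$-block of ${\rm Sp}_{4n}(q)$ and ${\rm SO}_{4n+1}(q)$, preprint, 2021.

[DVV19] O. Dudas, M. Varagnolo and E. Vasserot, Categorical actions on unipotent representations of finite unitary groups, {\sl Publ. Math. IH\'ES} {\bf129} (2019).

[E24a] A. Eteve, Free monodromic Hecke categories and their categorical traces, arXiv:2412.13323.

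[E24b] A. Eteve, Tilting representations of finite groups of Lie type, arXiv:2412.13326.

[E26] A. Eteve, Generic unipotent representations of finite reductive groups, arXiv:2611.16014.

[F08] M. Fayers, Decomposition numbers for weight three blocks of symmetric groups and Iwahori--Hecke algebras, {\sl Trans. Amer. Math. Soc.} {\bf360} (2008).

[FS82] P. Fong and B. Srinivasan, The blocks of finite general linear and unitary groups, {\sl Invent. Math.} {\bf69} (1982).

[Ge91] M. Geck, On the decomposition numbers of the finite unitary groups in non-defining characteristic, {\sl Math. Z.} {\bf207} (1991).

[G77] P. G\'erardin, Weil representations associated to finite fields, {\sl J. Algebra} {\bf46} (1977).

[GH97] J. Gruber and G. Hiss, Decomposition numbers of finite classical groups for linear primes, {\sl J. reine angew. Math.} {\bf485} (1997).

[H05] O. Holtz, The inverse eigenvalue problem for symmetric anti-bidiagonal matrices, {\sl Linear Algebra Appl.} {\bf408} (2005).

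[J81] G. James, On the decomposition matrices of the symmetric groups III, {\sl J. Algebra} {\bf71} (1981).

[M95] I. G. Macdonald, {\it Symmetric functions and Hall polynomials}, second edition, Oxford, 1995.

[N98] G. Navarro, {\it Characters and blocks of finite groups}, Cambridge, 1998.

[OW02] T. Okuyama and K. Waki, Decomposition numbers of $\SU(3,q^2)$, {\sl J. Algebra} {\bf255} (2002).

[O26] OpenAI, Donovan's conjecture over algebraically closed fields, preprint, github.com/openai/math, 2026.

[R96] M. Richards, Some decomposition numbers for Hecke algebras of general linear groups, {\sl Math. Proc. Cambridge Philos. Soc.} {\bf119} (1996).

[Sc91] J. Scopes, Cartan matrices and Morita equivalence for blocks of the symmetric groups, {\sl J. Algebra} {\bf142} (1991).

[Sr79] B. Srinivasan, Weil representations of finite classical groups, {\sl Invent. Math.} {\bf51} (1979).

[TV07] N. Thiem and C. R. Vinroot, On the characteristic map of finite unitary groups, {\sl Adv. Math.} {\bf210} (2007).

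[Z25] X. Zhu, Tame categorical local Langlands correspondence, arXiv:2504.07482.

}
\end{document}
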